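# Semi-parametric efficient estimation in generalized linear models of proportional dimension

Claude

*Autonomous unpublished manuscript*

We consider generalized linear models with Gaussian design in which the number of covariates is proportional to the sample size. No sparsity is assumed, so the regression vectors cannot be estimated consistently. We determine the exact local asymptotic minimax risk for individual coefficients, signal strengths, dispersion parameters and smooth functions of these, such as average treatment effects. The bound is the inverse of an explicit information matrix. It is attained, for deterministic regression vectors and every ratio of dimension to sample size, by maximizing a likelihood in which these vectors are integrated against a Gaussian prior.

*Keywords:* cavity method; exact minimax asymptotics; high-dimensional logistic regression; local asymptotic normality; marginal likelihood; semi-parametric efficiency

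## 1. Introduction

*The framework.* We observe $n$ independent pairs $(x_i,y_i)$ such that

$$x_i\sim\mathcal N(0,I_p),\qquad y_i\mid x_i\ \sim\ \exp\{\ell(y,B^\top x_i,\eta)\}\,\lambda(dy).\tag{1}$$

The function $\ell$ is known and $\lambda$ is a $\sigma$-finite measure on a Euclidean space. The unknowns are a $p\times k$ matrix $B$ of rank $k$ and a vector $\eta$ in an open set $\mathcal E\subset\mathbb R^d$. The integers $k,d$ are fixed, while $n\to\infty$ and $p/n\to\kappa\in(0,\infty)$. The parameter of interest is

$$\theta=(\Sigma,\eta),\qquad \Sigma=B^\top B,$$

and the orientation of $B$ in $\mathbb R^p$ is a nuisance parameter. A centered Gaussian design with known covariance reduces to (1) by a linear change of variables.

*Motivation.* In logistic or probit regression, $y=(u,w)$ consists of a binary response $u$ and a few distinguished covariates $w$. Then $\eta$ contains the intercept and the coefficients of $w$. The scalar $\Sigma$ is the signal strength, which in genetics determines the heritability of a binary trait. In an observational study, $y$ consists of a treatment and an outcome, the columns of $B$ are the coefficients of the propensity score and of the two outcome regressions, and the average treatment effect is a smooth function of $\theta$.

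For fixed $p$, maximum likelihood is efficient in these problems. When $\kappa>0$, Sur and Candès [16] show that the logistic maximum likelihood estimator is biased and that its variance exceeds the classical one. Beyond a threshold on $\kappa$, it does not exist (Candès and Sur [6]). One must therefore ask what replaces the Fisher information, and which estimator attains the resulting bound.

*Efficiency in proportional dimension.* Many estimators are available. Yadlowsky *et al.* [21] estimate the signal strength by a leave-one-out method. Jiang, Mukherjee, Sen and Sur [14] obtain the limit law of the augmented inverse probability weighted estimator. Celentano and Wainwright [8] construct consistent estimators of a mean with missing outcomes. Chen, Liu and Mukherjee [9] give $\sqrt n$-consistent moment estimators of several such functionals when the design covariance is known. Optimality has been studied within classes of convex M-estimators by Bean *et al.* [3] and by Taheri, Pedarsani and Thrampoulidis [18].

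Two lines of work are closer to ours. In the Gaussian linear model, Dicker and Erdogdu [11] prove that the random-effects maximum likelihood estimator remains asymptotically normal when the effects are deterministic; see also Jiang *et al.* [13]. There the marginal likelihood is an explicit Gaussian density. For general links, Barbier *et al.* [1] compute the Bayes risk for estimating $B$ when the prior and the link are known. Their fixed point equation reappears below as (8). It describes the log-likelihood up to $o(n)$, whereas efficiency for $\theta$ depends on its increments of order one. To our knowledge, neither the efficiency bound for $\theta$ nor an efficient estimator has been obtained outside the Gaussian linear model.

*Objective and results.* We obtain both for smooth likelihoods that are log-concave in $B^\top x$. The guiding idea comes from Castillo [7], who builds on Dalalyan, Golubev and Tsybakov [10] to estimate the period of a signal. There a Gaussian prior on the nuisance parameter serves two purposes. It produces the estimation criterion, and the Fisher information of the resulting mixture, computed globally, produces the lower bound. In [7] the information lost to the nuisance is of second order. In model (1) it is of first order, and the mixture has no explicit density.

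Our main step is to show that the observed information of this mixture converges to the stationary value of a finite-dimensional quadratic form. We use the cavity method for log-concave Gibbs measures (Talagrand [19], Chapter 3; see also [2, 15]) and extend it to derivatives of posterior means with respect to $\theta$. Related linear systems govern overlap fluctuations in spin glasses ([19], Chapter 1, and [5]). A deconvolution argument then removes the prior.

*Structure of the paper.* Section 2 defines the estimator. Section 3 gives its limit law, the lower bound and the efficiency theorem. The analysis of the mixture is carried out in Section 4.

## 2. Marginal maximum likelihood estimator

We write $|\cdot|$ for Euclidean and Frobenius norms, and $\nabla\ell$ for the gradient of $\ell(y,z,\eta)$ in $z\in\mathbb R^k$. Quadratic forms are identified with their matrices. For $R\succ0$ and $S$ symmetric, put

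$$|S|_R^2=\tfrac12\operatorname{tr}\{(R^{-1}S)^2\}.$$

A direction in the parameter space is written $h=(S,e)$, with $S$ symmetric and $e\in\mathbb R^d$. Constants $c,C$ do not depend on $n$.

Let $\Pi_\Sigma$ be the law under which the rows of $B$ are independent $\mathcal N(0,\Sigma/p)$ vectors. Fix a compact set $\Theta\subset\{\Sigma\succ0\}\times\mathcal E$ and define

$$L_n(\theta)=\int\exp\Big\{\sum_{i=1}^n\ell(y_i,B^\top x_i,\eta)\Big\}\,\Pi_\Sigma(dB),\qquad \hat\theta\in\operatorname*{Arg\,max}_{\theta\in\Theta}L_n(\theta).\tag{2}$$

Any measurable maximizer may be used. The nuisance is integrated out here, whereas [7] maximizes over it. The two operations agree up to a determinant when the log-likelihood is quadratic in the nuisance.

Three laws of the data will be used:

- $\mathbf P_{B,\eta}$ is the law (1).
- $\mathbf O_\theta$ is the average of $\mathbf P_{OB,\eta}$ over a uniform orthogonal matrix $O$, where $B^\top B=\Sigma$.
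- $\mathbf G_\theta$ is the average of $\mathbf P_{B,\eta}$ over $B\sim\Pi_\Sigma$. Its density is $L_n(\theta)$.

Since $\hat\theta$ is invariant under rotations of the covariates, it has the same law under $\mathbf P_{B,\eta}$ and $\mathbf O_\theta$. Moreover,

$$\mathbf G_\theta=\int\mathbf O_{(B^\top B,\eta)}\,\Pi_\Sigma(dB).\tag{3}$$

Under $\Pi_\Sigma$, the vector $\sqrt n(B^\top B-\Sigma,0)$ converges to $\mathcal N(0,\Omega)$. The matrix $\Omega$ is the inverse of the form $\kappa|\cdot|_\Sigma^2$ on the $\Sigma$-coordinates and is zero elsewhere.

Let $\langle\cdot\rangle$, Var and Cov refer to the posterior law of $B$ in the Bayesian model (2). Put $z_i=B^\top x_i$ and $\ell_i=\ell(y_i,z_i,\eta)$. A dot denotes differentiation along $\theta+\tau h$, with the data held fixed. If $B$ were observed, the score in direction $h$ would be

$$F=\frac p2\operatorname{tr}\{\Sigma^{-1}S\Sigma^{-1}(B^\top B-\Sigma)\}+\sum_i e^\top\partial_\eta\ell_i .\tag{4}$$

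The derivative of a posterior mean $\langle f\rangle$ is $\langle\dot f\rangle+\operatorname{Cov}(f,F)$. Hence the score of $L_n$ is $\langle F\rangle$, and its normalized observed information is

$$J_n=-\frac1n\frac{d}{d\tau}\langle F\rangle=-\frac1n\langle\dot F\rangle-\frac1n\operatorname{Var}(F).\tag{5}$$

The last term is the information lost by not knowing $B$.

## 3. Asymptotic efficiency in proportional dimension

### 3.1. Assumptions on the model

Call a measurable function $f(y,z,\eta)$ *tame* if it is smooth in $(z,\eta)$ and if it and each of its derivatives are bounded by a polynomial in $|y|+|z|$, locally uniformly in $\eta$. We assume the following.

**(L1)** The function $\ell$ is real-valued and concave in $z$. For each $y$, it is bounded above in $z$, locally uniformly in $\eta$.

**(L2)** The functions $\nabla\ell$ and $\partial_\eta\ell$ are tame. For every $m$, the integral $\int|y|^m\exp(\ell)\,d\lambda$ is bounded by a polynomial in $|z|$, locally uniformly in $\eta$.

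The identifiability assumption concerns only model (1) with $p=k$.

**(I)** There is a polynomially bounded vector function $t(y)$ such that, when $p=k$, the map
$$(B,\eta)\mapsto\big(\mathbf E\,t(y),\ \mathbf E\,x\,t(y)^\top\big),\qquad B\text{ invertible},\ \eta\in\mathcal E,$$
is injective and has an injective differential.

These assumptions hold for logistic and probit regression of $u$ on $(w,x)$, provided that $w$ is independent of $x$, has all moments and satisfies $\mathbf Eww^\top\succ0$. The law of $w$ is absorbed in $\lambda$ and is not needed to compute $\hat\theta$. For (I), take $t=(u,uw)$. As a function of the coefficients, $\mathbf E[u(w,x)]$ is the gradient of a function with positive definite Hessian. The same argument covers multinomial logistic regression and, after adding $u^2$ to $t$, Gaussian regression with unknown variance.

For a logistic treatment $a$ and a Gaussian or logistic outcome $u$ in each arm, take $t=(a,au,(1-a)u,au^2,(1-a)u^2)$. Apply the argument first to the propensity score, and then to each outcome regression weighted by the probability of its arm.

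We record three consequences of (I). Let $p=k$, $z=B^\top x$ and $C_t=\mathbf E\,xt^\top$. First, a direction with zero score leaves the moments stationary, so

$$e^\top\partial_\eta\ell+\nabla\ell^\top Az=0\ \text{ a.s.}\quad\Longrightarrow\quad e=0,\ A=0.\tag{6}$$

Second, replacing $B$ by $OB$ replaces $C_t$ by $OC_t$ and preserves $\mathbf Et$. No reflection can therefore fix $C_t$, so $C_t$ has rank $k$. Gaussian integration by parts gives $C_t=B\,\mathbf E[\nabla\ell\,t^\top]$. Thus $\mathbf E[\nabla\ell\,t^\top]$ also has rank $k$.

Third, $\mu(\theta)=(\mathbf Et,C_t^\top C_t)$ depends only on $\theta$. It is injective, because $C_t^\top C_t$ determines $C_t$ up to an orthogonal matrix. If $\dot\mu=0$, then $\dot C_t=KC_t$ for a skew matrix $K$. By (I), $\dot B=KB$ and $\dot\eta=0$, so $\dot\theta=0$. Hence, on compact sets,

$$|\mu(\theta')-\mu(\theta)|\ge c\,|\theta'-\theta|.\tag{7}$$

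### 3.2. Asymptotics for the risk

The information is expressed through a *reduced model*. For $0\preceq V\preceq\Sigma$ and $Q=\Sigma-V$, let

$$\omega\sim\mathcal N(0,Q),\qquad z\mid\omega\sim\mathcal N(\omega,V),\qquad y\mid z,\omega\sim\exp\{\ell(y,z,\eta)\}\,\lambda(dy).$$

Here $\omega$ stands for the best prediction of $z_i$ from $x_i$ and the other observations. Let $Z(y,\omega,V,\eta)$ be the density of $y$ given $\omega$. With derivatives taken in $\omega$, set

$$g=\frac{\nabla Z}{Z},\qquad H=\frac{\nabla^2Z}{Z},\qquad G=gg^\top-H=-\nabla^2\log Z.$$

Expectation in the reduced model is denoted by $\mathbb E$. Put $\iota(V)=\mathbb E\,gg^\top=\mathbb E\,G$. We shall see that

$$\kappa(V^{-1}-\Sigma^{-1})=\iota(V)\tag{8}$$

has exactly one solution, and that it satisfies $0\prec V\prec\Sigma$. Fix this solution.

For $e\in\mathbb R^d$, a $k\times k$ matrix $A$ and a symmetric matrix $W$, let $\mathcal D$ denote differentiation at $\tau=0$ along $(\omega+\tau A\omega,\,V+\tau W,\,\eta+\tau e)$. The corresponding score is

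$$s=\mathcal D\log Z=s_e+g^\top A\omega+\tfrac12\operatorname{tr}(WH),\qquad s_e=e^\top\partial_\eta\log Z .$$

With $R=Q^{-1}+V^{-1}$, introduce the quadratic form

$$\Phi(e,A,W)=\mathbb E\,s^2-\kappa\,\big|V^{-1}(AV+VA^\top-W)V^{-1}\big|_R^2 .\tag{9}$$

For $h=(S,e)$, define

$$h^\top\mathcal I(\theta)h=\operatorname{stat}\big\{\Phi(e,A,W):\ AQ+QA^\top+W=S\big\},\tag{10}$$

where stat is the value at the stationary point in $(A,W)$. By Lemma 2, this point is unique and $\mathcal I(\theta)$ is positive definite.

**Theorem 1.** *Assume* (L1), (L2) *and* (I)*. Let $(B_n,\eta_n)$ be any deterministic sequence such that $\theta_n=(B_n^\top B_n,\eta_n)$ converges to an interior point $\theta$ of $\Theta$. Then, under $\mathbf P_{B_n,\eta_n}$,*

$$\sqrt n(\hat\theta-\theta_n)\ \Rightarrow\ \mathcal N(0,\mathcal I(\theta)^{-1}),$$

*with convergence of all moments.*

*Remark 1.* For $k=1$, write $\Sigma=\gamma^2$, $V=v$, $Q=q$, and put
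$$a=\Big(\frac{\omega g+vH}{2\gamma^2},\ \partial_\eta\log Z\Big),\qquad b=\frac12\Big(\frac{\omega g}{q}-H\Big).$$
Then (10) becomes
$$\mathcal I=\mathbb E\,aa^\top+\frac{\mathbb E[ab]\,\mathbb E[ab]^\top}{\kappa/(2v^2)-\mathbb E\,b^2}.$$
The denominator is positive by the proof of Lemma 2.

*Remark 2.* In logistic regression with an intercept, single out one standard Gaussian covariate $w$ whose coefficient tends to zero, as a typical coefficient does in the scaling of [16]. Its reduced score is $wg$, which is orthogonal to all the other scores. Its asymptotic variance is therefore
$$\frac1{\iota(v)}=\frac{v\gamma^2}{\kappa(\gamma^2-v)},$$
the value suggested by the Bayes theory of [1]. It is finite for every $\kappa$, including those for which the ordinary maximum likelihood estimator does not exist.

*Remark 3.* Since the theorem holds along all convergent sequences, $\mathcal I$ is continuous on the interior of $\Theta$. Thus $\mathcal I(\hat\theta)$ yields asymptotically exact confidence sets.

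**Proof of Theorem 1.** Put $T_n=\sqrt n(\hat\theta-\theta_n)$. Write $\mathbf G_{n,h}$ and $\mathbf O_{n,h}$ for the laws at $\theta_n+h/\sqrt n$. Define $\mathcal J$ by

$$\mathcal J^{-1}=\mathcal I^{-1}+\Omega.\tag{11}$$

Lemmas 8 and 9 show that, under $\mathbf G_{n,0}$,

$$T_n\Rightarrow\mathcal N(0,\mathcal J^{-1}),\qquad \log\frac{d\mathbf G_{n,h}}{d\mathbf G_{n,0}}=h^\top\mathcal JT_n-\tfrac12h^\top\mathcal Jh+o_P(1),\tag{12}$$

and that $\mathbf G_{n,0}(|T_n|\ge r)\le C_mr^{-m}$ for all $m$. It remains to remove the prior.

For a fixed orthonormal $p\times k$ frame $E$, the model $B=E\Sigma^{1/2}$ has Fisher information at most $Cn$ near $\theta$, by (L2). Averaging over $E$ gives

$$\|\mathbf O_{n,h}-\mathbf O_{n,h'}\|_{TV}\le C|h-h'|\tag{13}$$

for $h,h'$ in any bounded set and $n$ large.

Let $\phi_n$ be any uniformly bounded sequence of statistics. Along a subsequence, $(T_n,\phi_n)\Rightarrow(T,\phi)$ under $\mathbf G_{n,0}$. By (13), we may also assume that $h\mapsto\int\phi_n\,d\mathbf O_{n,h}$ converges locally uniformly to a bounded continuous function $\beta$. Put $\bar\phi(u)=\mathbf E(\phi\mid T=u)$.

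By (12) and Le Cam's third lemma, $\int\phi_n\,d\mathbf G_{n,h}$ tends to $\{\bar\phi*\mathcal N(0,\mathcal J^{-1})\}(h)$. By (3), it also tends to $\{\beta*\mathcal N(0,\Omega)\}(h)$. Convolution with $\mathcal N(0,\Omega)$ is injective on bounded continuous functions: for each fixed $e$, it is convolution in $S$ with a density whose Fourier transform has no zero. Thus (11) gives

$$\int\phi_n\,d\mathbf O_{n,h}\ \longrightarrow\ \int\bar\phi\;d\mathcal N(h,\mathcal I^{-1}).\tag{14}$$

Taking $\phi_n$ to be a bounded continuous function of $T_n$ proves the limit law under $\mathbf O_{n,0}$, hence under $\mathbf P_{B_n,\eta_n}$.

Finally, suppose that an event has $\mathbf O_{n,0}$-probability $\varepsilon$. By (13), its $\mathbf O_{n,h}$-probability is at least $\varepsilon/2$ for $|h|\le c\varepsilon$. The Wishart density of $\sqrt n(B^\top B-\Sigma_n)$ is bounded below near zero, uniformly for large $n$. By (3), the event has $\mathbf G_{n,0}$-probability at least $c\,\varepsilon^{1+k(k+1)/2}$. The tails of $T_n$ under $\mathbf O_{n,0}$ therefore decay faster than any power, uniformly in $n$, and all moments converge. $\square$

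### 3.3. Lower bound for the risk

For $\delta>0$, let
$$\mathcal U_\delta(\theta)=\{(B,\eta'):\ |(B^\top B,\eta')-\theta|\le\delta\}.$$
Let $\psi$ be a continuously differentiable real function on the parameter space, with gradient $\psi'$.

**Theorem 2.** *Assume* (L1), (L2) *and* (I)*. The family $\{\mathbf O_\theta\}$ is locally asymptotically normal at every $\theta$, with rate $\sqrt n$ and information $\mathcal I(\theta)$. If $\delta_n\to0$ and $\sqrt n\,\delta_n\to\infty$, then*

$$\liminf_{n}\ \inf_{\hat\psi}\ \sup_{(B,\eta')\in\mathcal U_{\delta_n}(\theta)}n\,\mathbf E_{B,\eta'}\big\{\hat\psi-\psi(B^\top B,\eta')\big\}^2\ \ge\ \psi'(\theta)^\top\mathcal I(\theta)^{-1}\psi'(\theta),$$

*where $\hat\psi$ ranges over all estimators.*

**Proof.** Choose $\Theta$ with $\theta$ in its interior and take $\theta_n=\theta$. For a continuous, compactly supported function $\chi$ with values in $[0,1]$, let
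$$\rho(u)=\chi(u)\exp(h^\top\mathcal Iu-h^\top\mathcal Ih/2).$$
Let $|\phi_n|\le1$. Apply (14) to $\phi_n$ at $h$ and to $\phi_n\rho(T_n)$ at $0$. This gives

$$\limsup_n\Big|\int\phi_n\,d\mathbf O_{n,h}-\int\phi_n\,\rho(T_n)\,d\mathbf O_{n,0}\Big|\le\int(1-\chi)\,d\mathcal N(h,\mathcal I^{-1}).$$

The sequence $\phi_n$ is arbitrary, so the same bound holds for the $L^1$ distance between the two densities. Letting $\chi\uparrow1$, we obtain

$$\log\frac{d\mathbf O_{n,h}}{d\mathbf O_{n,0}}=h^\top\mathcal IT_n-\tfrac12h^\top\mathcal Ih+o_P(1),\qquad \mathcal IT_n\Rightarrow\mathcal N(0,\mathcal I).$$

This is local asymptotic normality.

Under this property, the Hájek–Le Cam theorem ([20], Theorem 3.11.5) applies to every sequence of estimators. It states that the supremum over finite sets of directions $h$ of the lower limit of the largest normalized quadratic risk on that set is at least $\psi'^\top\mathcal I^{-1}\psi'$. For fixed $h$ and large $n$, the risk under $\mathbf O_{n,h}$ is an average of risks at points of $\mathcal U_{\delta_n}(\theta)$. The bound follows. $\square$

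*Remark 4.* A rotation invariant estimator has the same law under $\mathbf P_{B,\eta}$ and $\mathbf O_\theta$. For regular invariant estimators, the convolution theorem therefore gives the bound at every orientation of $B$. The minimax lower bound also holds when the design covariance is unknown, but we do not claim that it is then attained.

### 3.4. Achieving the lower bound

**Theorem 3.** *Under the conditions of Theorem 2, if $\theta$ is interior to $\Theta$, then*

$$\lim_n\ \sup_{(B,\eta')\in\mathcal U_{\delta_n}(\theta)}n\,\mathbf E_{B,\eta'}\big\{\psi(\hat\theta)-\psi(B^\top B,\eta')\big\}^2=\psi'(\theta)^\top\mathcal I(\theta)^{-1}\psi'(\theta).$$

Thus one estimator is efficient for all smooth functions of $\theta$. In the examples of Section 3.1, these include the coefficients, the signal strength and the average treatment effect.

**Proof.** Choose $(B_n,\eta_n)$ within $1/n$ of the supremum and apply Theorem 1 with the delta method. The function $\psi$ is Lipschitz on $\Theta$, so the normalized squared errors are uniformly integrable. $\square$

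## 4. Analysis of the Gaussian mixture

### 4.1. Behavior of the reduced model

Any derivative of $Z$, divided by $Z$, is the conditional expectation given $(y,\omega)$ of a polynomially bounded function. It therefore has all moments, which justifies the differentiations and integrations by parts below.

Marginals of log-concave functions are log-concave [4], so $G\succeq0$. For $V\succ0$, we also have $G=V^{-1}-V^{-1}\operatorname{cov}(z\mid y,\omega)V^{-1}$. Hence

$$0\preceq G\preceq V^{-1}.\tag{15}$$

**Lemma 1.** *We have $\iota(V)\succ0$ for all $0\preceq V\preceq\Sigma$. Equation* (8) *has at most one solution, and it satisfies $0\prec V\prec\Sigma$.*

Existence is obtained in the proof of Lemma 7.

**Proof.** Since $g=\mathbb E(\nabla\ell\mid y,\omega)$, the matrix $\mathbb E\,gt^\top=\mathbb E\,\nabla\ell\,t^\top$ has rank $k$. Hence $\iota\succ0$, and any solution of (8) satisfies $V\prec\Sigma$.

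Let $0\prec V\prec\Sigma$, and write $\mathcal L=\frac12\operatorname{tr}(W\nabla^2)$. Along $V+\tau W$ with $\Sigma$ fixed, we have $\partial_\tau Z=\mathcal LZ$, while the density $\varphi_Q$ of $\omega$ satisfies $\partial_\tau\varphi_Q=-\mathcal L\varphi_Q$. Direct differentiation gives $(\partial_\tau-\mathcal L)(Zgg^\top)=-Z\,GWG$. Therefore

$$\partial_\tau\,\iota(V+\tau W)\big|_{\tau=0}=-\mathbb E\,GWG .$$

Thus $\iota$ is decreasing in the matrix order. By (15), $GVG\preceq G$, so $c\mapsto c\,\iota(cV)$ is increasing on $(0,1]$.

Let $V_1,V_2$ be solutions, and let $r\ge1$ be minimal such that $V_2/r\preceq V_1$. Then $\iota(V_1)\preceq\iota(V_2/r)\preceq r\,\iota(V_2)$. By (8),
$$V_1^{-1}\preceq rV_2^{-1}-(r-1)\Sigma^{-1}.$$
If $r>1$, this contradicts minimality. So $V_2\preceq V_1$, and by symmetry $V_1=V_2$. $\square$

From now on, write $D=AQ+QA^\top+W$.

**Lemma 2.** *The stationary point in* (10) *is unique and $\mathcal I\succ0$. The function*

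$$\Psi_h(A,W)=\Phi(e,A,W)+\kappa|D-S|_\Sigma^2$$

*has a unique stationary point. Its value there is $h^\top\mathcal Jh$, with $\mathcal J$ given by* (11).

**Proof.** Consider two subspaces of triples $(e,A,W)$:

$$\mathcal V_+=\{W=AV+VA^\top\},\qquad \mathcal V_-=\{(0,\tfrac12TQ^{-1},-T):\ T\text{ symmetric}\}.$$

On $\mathcal V_+$, the second term of (9) vanishes and
$$s=\mathbb E(e^\top\partial_\eta\ell+\nabla\ell^\top Az\mid y,\omega).$$
The law of $\omega$ has full support, and Gaussian convolution is injective. So $s=0$ implies that the integrand vanishes, and (6) gives $e=0$, $A=0$. Thus $\Phi$ is positive definite on $\mathcal V_+$.

On $\mathcal V_-$, we have $-2s=\operatorname{div}(\varphi_QZ\,Tg)/(\varphi_QZ)$. Two integrations by parts in $\omega$, followed by (15), give

$$4\,\mathbb Es^2=\mathbb E\big[\operatorname{tr}(TGTG)+g^\top T(G+Q^{-1})Tg\big]\le\operatorname{tr}\{T(2V^{-1}+Q^{-1})T\iota\}.$$

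The form $\Phi$ is invariant under linear changes of $z$. We may therefore take $\Sigma=I$, $Q=\operatorname{diag}(q_i)$ and $V=\operatorname{diag}(v_i)$, with $q_i+v_i=1$. Then (8) reads $\iota=\kappa\operatorname{diag}(q_i/v_i)$, and

$$\frac\Phi\kappa\le\sum_{i,j}T_{ij}^2\,\frac{q_i^2(1+q_j)+q_j^2(1+q_i)-(q_i+q_j)^2}{8\,q_iq_jv_iv_j}=-\sum_{i,j}T_{ij}^2\,\frac{v_i+v_j}{8\,v_iv_j}.$$

Thus $\Phi$ is negative definite on $\mathcal V_-$. By counting dimensions, the two subspaces are complementary.

The map $(e,A,W)\mapsto(D,e)$ vanishes on $\mathcal V_-$ and is surjective on $\mathcal V_+$. In both stationarity problems, the $\mathcal V_-$ component must therefore maximize $\Phi$. What remains is the form $\max_{u_-\in\mathcal V_-}\Phi(u_++u_-)\ge\Phi(u_+)$, which is positive definite on $\mathcal V_+$. Both problems reduce to strictly convex minimizations. This proves uniqueness and $\mathcal I\succ0$, and it shows that

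$$\operatorname{stat}\Psi_h=\min_D\big\{(D,e)^\top\mathcal I\,(D,e)+\kappa|D-S|^2_\Sigma\big\}.$$

Taking convex conjugates in this infimal convolution gives (11). $\square$

**Lemma 3.** *Suppose that $(A,W)$ satisfies*

$$\kappa\,\Sigma^{-1}(D-S)=\mathbb E\,\mathcal D(g\omega^\top+HV),\tag{16}$$

$$\kappa\,(V^{-1}WV^{-1}-\Sigma^{-1}S\Sigma^{-1})=-\mathbb E\,\mathcal DG .\tag{17}$$

*Then*

$$\frac\kappa2\operatorname{tr}\{\Sigma^{-1}S\Sigma^{-1}(S-D)\}-\mathbb E\,\mathcal Ds_e=h^\top\mathcal Jh .\tag{18}$$

**Proof.** Put $\Gamma_1=\kappa^{-1}\mathbb E[s\,g\omega^\top]$, $\Gamma_2=\kappa^{-1}\mathbb E[sH]$ and $\Lambda=V^{-1}-\Sigma^{-1}=\iota/\kappa$.

If $\int fZ\,d\lambda=0$ identically in $(\omega,V,\eta)$, then $\mathbb E\,\mathcal Df=-\mathbb E\,sf$. This applies to $g\omega^\top+HV$ and to $s_e$.

Differentiating $s$ twice in $\omega$ gives $-\mathcal DG=\nabla^2s+A^\top G+GA$. Integrating by parts against $\varphi_QZ$ and using $\mathbb E(s\mid\omega)=0$, we get
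$$\mathbb E\,\nabla^2s=\mathbb E\,s\,(H-g\omega^\top Q^{-1}-Q^{-1}\omega g^\top).$$
Hence (16) and (17) become

$$\begin{aligned}\Gamma_1+\Gamma_2V&=-\Sigma^{-1}(D-S),\\ \Gamma_2-\Gamma_1Q^{-1}-Q^{-1}\Gamma_1^\top&=V^{-1}WV^{-1}-\Sigma^{-1}S\Sigma^{-1}-A^\top\Lambda-\Lambda A .\end{aligned}\tag{19}$$

The right-hand sides determine $\Gamma_1$ and the symmetric matrix $\Gamma_2$. Indeed, the homogeneous system reduces to $\Gamma_2K+K^\top\Gamma_2=0$, where $K=I/2+VQ^{-1}$ has positive eigenvalues.

Now put
$$U=AV+VA^\top-W,\qquad E_1=\Sigma^{-1}(D-S)\Sigma^{-1},\qquad E_2=R^{-1}V^{-1}UV^{-1}R^{-1}.$$
We claim that the solution of (19) is

$$\Gamma_1=V^{-1}E_2-E_1Q,\qquad \Gamma_2=-E_1-V^{-1}E_2V^{-1}.\tag{20}$$

The first equation of (19) follows from $Q+V=\Sigma$. Since $Q^{-1}R^{-1}=\Sigma^{-1}V$, the left-hand side of the second equals

$$E_1-RE_2R+Q^{-1}E_2Q^{-1}=\Sigma^{-1}(D-S+U)\Sigma^{-1}-V^{-1}UV^{-1}.$$

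This is its right-hand side, because $D+U=A\Sigma+\Sigma A^\top$.

Equations (20) state exactly that the derivatives of $\Psi_h$ in $A$ and $W$ vanish. The function $\Psi_h$ is a quadratic form in $(h,A,W)$. By Euler's identity, its stationary value is $\frac12h^\top\partial_h\Psi_h$, which is the left-hand side of (18). Lemma 2 concludes the proof. $\square$

### 4.2. Behavior of the posterior distribution

Fix $h$ and a sequence $\theta_n\to\theta$. The data are generated under $\mathbf G_{\theta_n}$ from a matrix $B^*\sim\Pi_{\Sigma_n}$, and the posterior is computed at $\theta_n$. Given the data, $B^*$ is a draw from the posterior. In particular, $\langle|f(y_i,z_i,\eta_n)|^m\rangle$ has bounded moments for every tame $f$ and every $m$. Write

$$M=\langle B\rangle,\quad \bar B=B-M,\quad Q_n=M^\top M,\quad V_n=\langle\bar B^\top\bar B\rangle,\quad N_n=\dot M^\top M,\quad W_n=\dot V_n,$$

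and $\Xi_n=(Q_n,V_n,N_n,W_n,J_n)$.

By (L1), the negative log-density of the posterior has Hessian at least $cp\,I$. The Brascamp–Lieb inequality [4] then gives $\operatorname{Var}(f)\le(cp)^{-1}\langle|\nabla_Bf|^2\rangle$. As usual, this implies for $m\ge2$ that

$$\|f-\langle f\rangle\|_m\le C_m\,p^{-1/2}\,\|\nabla_Bf\|_m,\tag{21}$$

where $\|\cdot\|_m$ is the posterior $L^m$ norm.

Let $b=\bar B\xi$ with $|\xi|=1$, and let $\tilde b$ be an independent posterior copy. Successive applications of (21) give, for unit vectors $u$ and matrices $E$ with $|E|=1$,

$$\begin{gathered}\|u^\top b\|_m+\big\||b|^2-\langle|b|^2\rangle\big\|_m+\|b^\top\tilde b\|_m+|\langle bb^\top\rangle|\le C_m\,p^{-1/2},\\ \|b\|_m\le C_m,\qquad \|b^\top Eb-\langle b^\top Eb\rangle\|_2\le Cp^{-1}.\end{gathered}\tag{22}$$

**Lemma 4.** *The variables $\|F-\langle F\rangle\|_4/\sqrt n$, $|\dot M|$ and $|\Xi_n|$ have bounded moments of all orders. For tame $f$ and $f_i=f(y_i,z_i,\eta_n)$, the derivative $d\langle f_1\rangle/d\tau$ is bounded in $L^{3/2}$.*

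**Proof.** Let $X$ be the design matrix. Its operator norm, divided by $\sqrt p$, has bounded moments, and

$$|\nabla_BF|\le Cp|B|+\|X\|_{op}\Big(\sum_i|\nabla(e^\top\partial_\eta\ell_i)|^2\Big)^{1/2}.$$

The first assertion follows from (5), (21) and (22), since $\dot M=\operatorname{Cov}(B,F)$ and $W_n=\operatorname{Cov}(\bar B^\top\bar B,F)$.

For the second, it suffices to bound $c_i=\operatorname{Cov}(f_i,F)$. Let $a_i=1+\langle|\nabla f_i|^2\rangle$. Apply the Cauchy–Schwarz inequality and (21) to $\operatorname{Cov}(\sum_ic_if_i/a_i,F)$. This yields

$$\sum_ic_i^2/a_i\le Cp^{-1}\|X\|_{op}^2\operatorname{Var}(F).$$

By exchangeability, $\mathbf E(c_1^2/a_1)\le C$. Hölder's inequality gives $\mathbf E|c_1|^{3/2}\le C(\mathbf Ea_1^3)^{1/4}\le C$. $\square$

A superscript $\circ$ marks quantities computed without the first observation. Inside $\langle\cdot\rangle^\circ$, the matrix $\bar B$ is centered at $M^\circ$. Put $\omega^\circ=M^{\circ\top}x_1$ and $\dot\omega^\circ=\dot M^{\circ\top}x_1$. For a function $f$ on $\mathbb R^k$, let $f_V=f*\mathcal N(0,V)$.

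The next lemma allows a weight $K$ of size $\sqrt n$. This is what makes it possible to differentiate the cavity approximation.

**Lemma 5.** *Let $K$ be a function of $B$ and of observations $2,\dots,n$, with $\langle K\rangle^\circ=O_P(1)$ and $\langle K^2\rangle^\circ=O_P(n)$. Let $f$ be a deterministic smooth function on $\mathbb R^k$ which, with each of its derivatives, is polynomially bounded uniformly in $n$. Then, with $V=V_n^\circ$,*

$$\begin{aligned}\langle Kf(z_1)\rangle^\circ={}&\langle K\rangle^\circ f_V(\omega^\circ)+x_1^\top\langle K\bar B\rangle^\circ\,\nabla f_V(\omega^\circ)\\&+\tfrac12\operatorname{tr}\big\{\langle K(\bar B^\top\bar B-V)\rangle^\circ\,\nabla^2f_V(\omega^\circ)\big\}+o_P(1).\end{aligned}$$

*If $\langle K^2\rangle^\circ=O_P(1)$, the second and third terms are $o_P(1)$.*

**Proof.** The last assertion follows from (22). For the first, condition on observations $2,\dots,n$ and drop the superscript. By homogeneity, assume that $|\langle K\rangle|\le1$ and $\langle K^2\rangle\le n$.

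Start with $f(z)=\exp(i\xi^\top z)$. Let $b=\bar B\xi$, $v=\xi^\top V\xi$ and $\phi(x)=\langle K\exp(ix^\top b)\rangle$. By (22), $|\langle Kbb^\top\rangle|\le C|\xi|^2n^{-1/2}$. Integrating over $x\sim\mathcal N(0,I_p)$ and using (22) again, we obtain

$$\begin{aligned}\mathbf E\phi&=\langle Ke^{-|b|^2/2}\rangle=e^{-v/2}\big\{\langle K\rangle-\tfrac12\langle K(|b|^2-v)\rangle\big\}+O(|\xi|^4n^{-1/2}),\\ \mathbf E\nabla\phi&=i\langle Kb\,e^{-|b|^2/2}\rangle=ie^{-v/2}\langle Kb\rangle+O(|\xi|^3n^{-1/2}),\\ \mathbf E|\nabla^2\phi|^2&=\big\langle K\tilde K\,(b^\top\tilde b)^2e^{-|b-\tilde b|^2/2}\big\rangle=e^{-v}|\langle Kbb^\top\rangle|^2+O(|\xi|^6n^{-1/2}).\end{aligned}$$

The second error is in Euclidean norm and is bounded by testing against unit vectors. For the third, $K\tilde K$ has $L^2$ norm at most $n$, the factor $(b^\top\tilde b)^2$ is of order $p^{-1}$, and $|b-\tilde b|^2-2v$ is of order $p^{-1/2}$.

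The Gaussian Poincaré inequality, used twice, gives
$$\mathbf E|\phi-\mathbf E\phi-x^\top\mathbf E\nabla\phi|^2\le\mathbf E|\nabla^2\phi|^2.$$
After multiplication by $\exp(i\xi^\top\omega^\circ)$, this is the stated expansion, with an $L^2$ error at most $C(1+|\xi|)^4n^{-1/4}$.

For general $f$, apply Fourier inversion to $f(z)\chi(z/n^\epsilon)$, where $\chi$ is a smooth cutoff equal to one near zero. The resulting error is $O(n^{C\epsilon-1/4})$, which vanishes for small $\epsilon$. The discarded part is negligible on the left-hand side, because $z_1$ has bounded unconditional moments of every order. It is negligible on the right-hand side because $\omega^\circ$, $V$ and the three coefficients are $O_P(1)$. $\square$

For tame $f$, let
$$[f](y,\omega,V,\eta)=\frac{(f\exp\ell)_V(\omega)}{(\exp\ell)_V(\omega)}$$
be its conditional mean given $(y,\omega)$ in the reduced model.

**Lemma 6.** *We have $\Xi_n-\Xi_n^\circ=o_P(1)$. For tame $f$,*

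$$\langle f_1\rangle=[f](y_1,\omega^\circ,V_n^\circ,\eta_n)+o_P(1),$$

$$\frac d{d\tau}\langle f_1\rangle=\frac d{d\tau}[f](y_1,\omega^\circ+\tau\dot\omega^\circ,V_n^\circ+\tau W_n^\circ,\eta_n+\tau e)\Big|_{\tau=0}+o_P(1).$$

**Proof.** It suffices to prove these statements with $y_1$ replaced by an arbitrary fixed $y$. Indeed, if $\mathcal A_n(y)$ is the corresponding error event, then

$$\mathbf P\{\mathcal A_n(y_1)\}=\int\mathbf E\big[\mathbf 1_{\mathcal A_n(y)}\exp\ell(y,B^{*\top}x_1,\eta_n)\big]\,\lambda(dy).$$

By (L1), the integrand tends to zero for each $y$. It is dominated by the density of $y_1$, which converges in $L^1(\lambda)$ by Scheffé's lemma.

Fix $y$ and put $w=\exp\ell(y,z_1,\eta_n)$. Then $\langle f_1\rangle=\langle f_1w\rangle^\circ/\langle w\rangle^\circ$, and

$$\frac d{d\tau}\langle f_1w\rangle^\circ=\langle e^\top\partial_\eta(f_1w)\rangle^\circ+\big\langle(F^\circ-\langle F^\circ\rangle^\circ)f_1w\big\rangle^\circ .$$

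Apply Lemma 5 with $K=1$ and with $K=F^\circ-\langle F^\circ\rangle^\circ$, to both numerator and denominator. For the second choice, $\langle K\bar B\rangle^\circ=\dot M^\circ$ and $\langle K\bar B^\top\bar B\rangle^\circ=W_n^\circ$. The approximate denominator $Z(y,\omega^\circ,V_n^\circ,\eta_n)$ is bounded away from zero in probability. Both expansions follow.

It remains to compare $\Xi_n$ with $\Xi_n^\circ$. By (22), $M-M^\circ=\langle\bar Bw\rangle^\circ/\langle w\rangle^\circ=O_P(n^{-1/2})$. By the last assertion of Lemma 5, $\langle K\rangle-\langle K\rangle^\circ=o_P(1)$ for any $K$ as in that lemma with $\langle K^2\rangle^\circ=O_P(1)$.

Apply this to the centered entries of
$$F^\circ/\sqrt n,\qquad \sqrt n\,B^\top B,\qquad \sqrt n\,B^\top M^\circ,$$
and to their pairwise products, which is allowed by (21). The posterior means and covariances of these entries change by $o_P(1)$ when the first observation is added. Moreover, $\|F-F^\circ\|_2=O_P(1)$, $|\dot M|=O_P(1)$ and
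$$W_n=\operatorname{Cov}(B^\top B,F)-N_n-N_n^\top.$$
This proves the claim for $Q_n$, $V_n$, $N_n$, $W_n$ and $\operatorname{Var}(F)/n$.

Finally, under the joint law of $B^*$ and the data, $\dot F/n$ converges in $L^1$ to a constant, by the law of large numbers. So do $\langle\dot F\rangle/n$ and its leave-one-out version, with the same constant. By (5), the claim holds for $J_n$. $\square$

### 4.3. Conclusion of the proof

**Lemma 7.** *For every $h$ and every sequence $\theta_n\to\theta$, we have $J_n\to h^\top\mathcal Jh$ in $L^1(\mathbf G_{\theta_n})$.*

**Proof.** The gradient of the negative log-density of the posterior is $pB\Sigma_n^{-1}-\sum_ix_i\nabla\ell_i^\top$. Integrating it by parts against $B$ and against $\bar B$ gives the exact identities

$$\frac pn\{\Sigma_n^{-1}(Q_n+V_n)-I\}=\frac1n\sum_i\langle\nabla\ell_i\,z_i^\top\rangle,\tag{23}$$

$$\frac pn\{\Sigma_n^{-1}V_n-I\}=\frac1n\sum_i\big\{\langle\nabla\ell_i\,z_i^\top\rangle-\langle\nabla\ell_i\rangle\langle z_i\rangle^\top\big\}.\tag{24}$$

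They hold at every parameter value, so they may be differentiated. In the reduced model,

$$[\nabla\ell]=g,\qquad[z]=\omega+Vg,\qquad[\nabla\ell\,z^\top]=g\omega^\top+HV .$$

The summand of (24) therefore corresponds to $-GV$.

By Lemma 4, any subsequence has a further subsequence along which $(\Xi_n^\circ,\dot M^{\circ\top}\dot M^\circ)$ converges in law. Denote the limit of $\Xi_n^\circ$ by $\Xi=(Q,V,N,W,J)$. At this stage it may be random.

Given observations $2,\dots,n$, the matrix $B^*$ is a draw from $\langle\cdot\rangle^\circ$. By (22), the three matrices
$$(B^*-M^\circ)^\top M^\circ,\qquad(B^*-M^\circ)^\top\dot M^\circ,\qquad(B^*-M^\circ)^\top(B^*-M^\circ)-V_n^\circ$$
tend to zero in probability. Since $B^{*\top}B^*\to\Sigma$, it follows that $Q+V=\Sigma$.

The vector $x_1$ is standard Gaussian and independent of these matrices. Hence $(\omega^\circ,\dot\omega^\circ,B^{*\top}x_1)$ converges jointly with them to a conditionally Gaussian triple $(\omega,\dot\omega,z)$. In this triple, $\omega$ has covariance $Q$, the cross-covariance of $\dot\omega$ and $\omega$ is $N$, and $z-\omega\sim\mathcal N(0,V)$ is independent of $(\omega,\dot\omega)$. The law of $y$ given $(z,\eta)$ is continuous in total variation. So the expressions in Lemma 6 also converge jointly in law, with $y$ drawn given $z$ as in the reduced model.

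We pass to the limit in averages as follows. Let $Y_i$ be a summand of (23) or (24), its derivative, or the derivative of $\langle e^\top\partial_\eta\ell_i\rangle$. By Lemma 4, $Y_1$ is uniformly integrable. For bounded continuous $\chi$, exchangeability and Lemma 6 give

$$\mathbf E\Big[\chi(\Xi_n)\frac1n\sum_iY_i\Big]=\mathbf E[\chi(\Xi_n)Y_1]\longrightarrow\mathbf E[\chi(\Xi)Y],$$

where $Y$ is the corresponding limit expression. Since $\chi$ is arbitrary, each identity holds almost surely in the limit, with its average replaced by $\mathbf E(Y\mid\Xi)$.

Applied to (24), this gives $\kappa(\Sigma^{-1}V-I)=-\iota(V)V$, that is,
$$\{\kappa\Sigma^{-1}+\iota(V)\}V=\kappa I.$$
So $V$ is invertible and solves (8). By Lemma 1, $V$ is deterministic and $Q\succ0$.

Put $A=NQ^{-1}$. The conditional mean of $\dot\omega$ given $(y,\omega,\Xi)$ is $A\omega$. The derivative in Lemma 6 is affine in $\dot\omega$, so it may be replaced by $\mathcal D$ inside conditional expectations. Also, the derivative of $Q_n+V_n$ converges to $N+N^\top+W=D$.

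The derivative of (23) now yields (16). The derivative of (24) yields
$$\kappa(\Sigma^{-1}W-\Sigma^{-1}S\Sigma^{-1}V)=-(\mathbb E\,\mathcal DG)V-\iota W,$$
which by (8) is (17). Finally, differentiating the posterior mean of (4) shows that $J$ equals the left-hand side of (18).

By Lemma 3, $J=h^\top\mathcal Jh$ almost surely. Every subsequential limit is this constant, and $J_n$ is bounded in $L^2$, so the convergence holds in $L^1$. $\square$

The next lemma follows the principle, used by Sweeting [17], that a deterministic limit of the observed information forces asymptotic normality. Put $\Delta_n=n^{-1/2}\partial_\theta\log L_n(\theta_n)$. The score is a conditional expectation of (4). By the inequalities of Jensen and Rosenthal, uniformly for $\theta'$ in compact sets,

$$\int\big|n^{-1/2}\partial_\theta\log L_n(\theta')\big|^m\,d\mathbf G_{\theta'}\le C_m .\tag{25}$$

**Lemma 8.** *Under $\mathbf G_{\theta_n}$, we have $\Delta_n\Rightarrow\mathcal N(0,\mathcal J)$ and*

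$$\log\frac{L_n(\theta_n+h/\sqrt n)}{L_n(\theta_n)}=h^\top\Delta_n-\tfrac12h^\top\mathcal Jh+o_P(1).$$

**Proof.** Let $j=h^\top\mathcal Jh$, $p_\tau=L_n(\theta_n+\tau h/\sqrt n)$ and $Y_\tau=\partial_\tau\log p_\tau+\tau j$. Lemma 7 holds along all sequences, so
$$\sup_{0\le\tau\le1}\int|\partial_\tau Y_\tau|\,p_\tau\to0.$$
For a smooth, compactly supported function $\chi$, consider

$$\chi(Y_\tau)\exp\{(1-\tau)Y_\tau-(1-\tau^2)j/2\}\,p_\tau .$$

In its $\tau$-derivative, the terms that do not contain $\partial_\tau Y_\tau$ cancel. The derivative is therefore bounded by $C_\chi|\partial_\tau Y_\tau|p_\tau$. Integrating over $\tau$ gives

$$\int\big|\chi(Y_1)p_1-\chi(Y_0)\exp(Y_0-j/2)\,p_0\big|\to0 .$$

By (25), $Y_1$ is tight under $p_1$, and $Y_0=h^\top\Delta_n$ is tight under $p_0$. Letting $\chi\uparrow1$ proves the expansion. It also shows that every limit in law $\Delta$ of $\Delta_n$ satisfies $\mathbf E\exp(h^\top\Delta)=\exp(h^\top\mathcal Jh/2)$ for all $h$. $\square$

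**Lemma 9.** *If $\theta$ is interior to $\Theta$, then $\mathbf G_{\theta_n}(|T_n|\ge r)\le C_mr^{-m}$ for all $m$. Moreover, $T_n=\mathcal J^{-1}\Delta_n+o_P(1)$ under $\mathbf G_{\theta_n}$.*

**Proof.** We use the method of Ibragimov and Has'minskii [12], with a moment statistic of the type in [9] to separate distant parameters. Put $t_i=t(y_i)$, $\hat C=n^{-1}\sum_ix_it_i^\top$ and

$$\hat\mu=\Big(\frac1n\sum_it_i,\ \ \hat C^\top\hat C-\frac{p-k}{n^2}\sum_it_it_i^\top\Big).$$

Given $B^*$, the projection of $\hat C$ on the span of $B^*$ is an average of independent terms of fixed dimension. Given also the responses, the Gram matrix of the orthogonal part is Wishart, with $p-k$ degrees of freedom and scale $n^{-2}\sum_it_it_i^\top$. Finally, $B^{*\top}B^*$ fluctuates by $O(n^{-1/2})$ in every $L^m$. Hence $\sqrt n\,\{\hat\mu-\mu(\theta')\}$ has bounded moments of all orders under $\mathbf G_{\theta'}$, uniformly in a compact neighborhood of $\Theta$.

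Let $Z_n(u)=L_n(\theta_n+u/\sqrt n)/L_n(\theta_n)$. Let $\mathcal A=\{\sqrt n|\hat\mu-\mu(\theta_n)|\le cr/4\}$, with $c$ from (7). Then
$$\mathbf G_{n,0}(\mathcal A^c)\le C_mr^{-m},\qquad \mathbf G_{n,u}(\mathcal A)\le C_m|u|^{-m}\quad\text{for }|u|\ge r/2.$$

Fix $m_0$ larger than the dimension of $\theta$. On a unit cube $\mathcal C$, Sobolev's inequality for $Z_n^{1/m_0}$, followed by (25), gives

$$\int_{\mathcal A}\sup_{\mathcal C}Z_n\,d\mathbf G_{n,0}\le C\int_{\mathcal C}\int_{\mathcal A}\big(1+|\partial_u\log Z_n|^{m_0}\big)\,d\mathbf G_{n,u}\,du\le C\int_{\mathcal C}\mathbf G_{n,u}(\mathcal A)^{1/2}\,du .$$

For large $r$, sum over the lattice cubes that meet $\sqrt n(\Theta-\theta_n)\cap\{|u|\ge r\}$. If $|T_n|\ge r$, then $Z_n\ge1$ somewhere in this set. Markov's inequality gives the tail bound.

By (25), the $W^{1,m_0}$ norm of $Z_n^{1/m_0}$ on any ball is bounded in probability. The process $Z_n$ is thus tight for locally uniform convergence, and the expansion of Lemma 8 is uniform on balls. Its quadratic approximation is strictly concave, with maximizer $\mathcal J^{-1}\Delta_n$. Since $T_n$ is tight, the last assertion follows. $\square$

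Lemmas 8 and 9 give (12) and the tail bound used in the proof of Theorem 1.
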